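\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[tmargin=2.0cm,bmargin=2.0cm,lmargin=3.0cm,rmargin=3.0cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}{Example}

\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eq}{\mathbf{e}_q}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title[Uniqueness for level-dependent L\'evy processes]{A sharp uniqueness criterion for level-dependent L\'evy processes}
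\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the equation $dU(t)=dX(t)-\phi(U(t))\,dt$, where $X$ is a real L\'evy process with characteristic exponent $\Psi$ and the rate function $\phi$ is merely bounded and Borel. From the cluster points of $i\Psi(\xi)/\xi$ at infinity we form an ordinary differential equation of second order. For every L\'evy process, a real cluster point or a pair of conjugate points of this equation yields a rate function for which uniqueness in law fails. If $\Psi$ is regularly varying and the L\'evy density is monotone, these are the only obstructions to strong well-posedness. For symmetric processes of this kind, the equation is well posed for all bounded Borel $\phi$ if and only if $\Psi(\xi)/\xi$ tends to infinity, or its upper and lower limits are finite and positive with ratio at most $\sqrt{(\pi+2)/(\pi-2)}$. In particular, adding independent noise can destroy uniqueness.
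\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A \textit{level-dependent L\'evy process} is a solution $U$ of the stochastic differential equation (SDE)
\begin{equation}\label{sde}
dU(t)=dX(t)-\phi(U(t))\,dt,
\end{equation}
in which $X$ is a real L\'evy process and $\phi$ is called the rate function. For spectrally negative $X$, Kyprianou and Loeffen \cite{KL} treated the refracted case $\phi=\delta\ind_{(b,\infty)}$. Czarna, P\'erez, Rolski and Yamazaki \cite{CPRY} built a theory of scale functions for non-decreasing $\phi$ that are locally Lipschitz or have finitely many steps. They observe that, outside this class and without a Brownian part, it is unclear whether \eqref{sde} determines a process at all. We ask which L\'evy processes, with jumps of either sign, make \eqref{sde} well posed for \emph{every} bounded Borel rate function.

Our main result is a criterion in terms of the characteristic exponent $\Psi$ of $X$. Put
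\begin{equation}\label{eq:c}
c(\xi)=\frac{i\Psi(\xi)}{\xi},\qquad
\Gamma=\{z\in\mathbb{C}:\ c(\xi_k)\to z\ \text{for some sequence }\xi_k\to+\infty\},
\end{equation}
and consider the following equation for a real function $R$ of a real variable $p$:
\begin{equation}\label{eq:jacobi}
R''(p)+2\sup_{z\in\Gamma}\Re\left(\frac{R'(p)}{z-p}+\frac{R(p)}{(z-p)^2}\right)=0.
\end{equation}
Let the values of $\phi$ be restricted to an open interval $I$. We show that uniqueness fails for some $\phi$ if $I$ meets $\Gamma$, or if a solution of \eqref{eq:jacobi} is positive between two zeros in $I$. This holds for every L\'evy process. We also show that there is no other obstruction when the exponent is regularly varying and the L\'evy density is comparable to $y^{-2}$ near the origin.

For $I=\R$ this answers the question for all L\'evy processes with a regularly varying exponent and a L\'evy density that is monotone near the origin. If $X$ is also symmetric, and $\ell_-\le\ell_+$ denote the lower and upper limits of $\Psi(\xi)/\xi$, then \eqref{sde} is well posed for all bounded Borel $\phi$ if and only if
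\begin{equation}\label{eq:threshold}
\ell_-=\infty\qquad\text{or}\qquad 0<\ell_+\le\kappa_*\ell_-<\infty,\qquad\text{where}\quad
\kappa_*=\sqrt{\frac{\pi+2}{\pi-2}}\approx2.122.
\end{equation}
Beyond this threshold we find the exact size of $\phi$ at which uniqueness is lost. Thus well-posedness is not decided by the order of growth of $\Psi$. Nor is it monotone in the noise: Example \ref{ex:loglog} adds an independent symmetric process to a Cauchy process and loses uniqueness, then adds another and regains it.

The proof has two parts, which follow the statements in Section \ref{sec:criterion}. In the first (Section \ref{sec:non}), we use convex integration to construct a periodic rate function with two stationary densities that travel at different speeds. In the second (Section \ref{sec:unique}), we extend two resolvent densities harmonically to a half-plane and compare them by a maximum principle, with a positive supersolution of \eqref{eq:jacobi} as a weight. Technical proofs are collected in the appendices. We do not know whether the criterion remains sufficient without regularity assumptions on $X$.

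Equation \eqref{sde} with irregular $\phi$ has been studied since the 1970s. Zvonkin \cite{Zvo} settled the Brownian case. Tanaka, Tsuchiya and Watanabe \cite{TTW} treated bounded Borel $\phi$ when the noise dominates the drift, as for symmetric stable processes of index greater than one, and gave counterexamples for index less than one. In the critical case, where only $\liminf\Re\Psi(\xi)/\xi>0$ is assumed, they proved uniqueness for bounded \emph{continuous} $\phi$; see Komatsu \cite{Kom} and Chaudru de Raynal, Menozzi and Priola \cite{CMP} for higher dimensions. For the Cauchy process, Tsuchiya \cite{Tsu} allowed Borel $\phi$ of \emph{small} supremum norm. Song and Xie \cite{SX} extended this to stable-like noise and recorded the case of large drifts as open. Hao and Zhang \cite{HZ} recently obtained Krylov estimates and weak existence for kinetic equations of order one without smallness. Our results show that on the line smallness can be dropped from the uniqueness theorem for some critical noises and not for others.

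Several ideas come from elsewhere. The Cauchy process with drift is the boundary trace of an obliquely reflected Brownian motion, which Burdzy, Chen, Marshall and Ramanan \cite{BCMR} studied for measurable reflection angles by complex analysis. Our counterexample is a one-dimensional relative of Nadirashvili's \cite{Nad} for diffusions in dimension at least three. We use convex integration in the Baire category form of \cite{DS}; it was applied to Fokker--Planck equations with Brownian noise and unbounded drift in \cite{LR}. The use of a high power of a weighted distance follows Kendall's work \cite{Ken} on martingales with a given terminal value.

\subsection{Basic notions and notation for L\'evy processes}\label{ss:basic}
Throughout, $X$ is a real L\'evy process with $X(0)=0$, relative to a filtration $(\mathcal{F}_t)$ satisfying the usual conditions. We write $\e[e^{i\xi X(t)}]=e^{-t\Psi(\xi)}$, where
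\[
\Psi(\xi)=-i\gamma\xi+\tfrac12\sigma^2\xi^2+\int_{\R}\big(1-e^{i\xi y}+i\xi y\ind_{\{|y|\le1\}}\big)\,\Pi(dy).
\]
The generator $L$ of $X$ multiplies $e^{i\xi x}$ by $-\Psi(\xi)=i\xi c(\xi)$. So $c(\xi)$ is a complex drift felt at frequency $\xi>0$, and $\Gamma$ is a closed, possibly empty, subset of $\{\Im z\ge0\}$.

A \textit{solution} of \eqref{sde} is an adapted process with $U(t)=U(0)+X(t)-\int_0^t\phi(U(s))\,ds$. When we say only that a solution exists, the filtered probability space may be chosen freely. Let $I$ be an open interval, possibly unbounded. An \textit{$I$-rate function} is a Borel function with values in a compact subset of $I$. We call \eqref{sde} \textit{well posed on $I$} if, for every $I$-rate function, every $x\in\R$ and every filtered space carrying $X$, there is exactly one solution with $U(0)=x$. This means strong existence and pathwise uniqueness, and it implies uniqueness in law.

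As in \cite{TTW}, we use that \emph{the maximum and the minimum of two solutions driven by the same $X$ are solutions}. Indeed, their difference $Z$ is Lipschitz in time, so $(Z^+)'=Z'\ind_{\{Z>0\}}$ almost everywhere.

Periodic always means $2\pi$-periodic. For a periodic measure or function $\mu$ we put
\[
\hat\mu(n)=\frac1{2\pi}\int_{[0,2\pi)}e^{inx}\mu(dx),\qquad n\in\Z.
\]
The set $\mathcal P$ of positive periodic measures with $\hat\mu(0)=1$ is identified with the set of laws on $\R/2\pi\Z$. The Lebesgue measure of a set $A$ is $|A|$.

\section{Conjugate points and the uniqueness criterion}\label{sec:criterion}

\subsection{Admissible intervals}
For complex $z$ and real $p\ne z$ let
\[
g_z(p)=2\Re\frac1{z-p},\qquad \M_zR=R''+g_zR'+g_z'R,\qquad \M R=\sup_{z\in\Gamma}\M_zR.
\]
Equation \eqref{eq:jacobi} reads $\M R=0$.

\begin{defi}\label{def:adm}
An \textit{arch} on $[\alpha,\beta]$ is a function $R\in C^2[\alpha,\beta]$ that vanishes at $\alpha$ and $\beta$ and is positive between them. Suppose that $\Gamma$ is non-empty and disjoint from $[\alpha,\beta]$. The points $\alpha<\beta$ are \textit{conjugate} if some arch on $[\alpha,\beta]$ satisfies $\M R=0$. An open interval is \textit{admissible} if it contains no point of $\Gamma$ and no pair of conjugate points. If $\Gamma$ is empty, every open interval is admissible.
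\end{defi}

We need the following facts of Sturm type.

\begin{lemma}\label{lem:sturm}
Suppose that $\Gamma\neq\emptyset$ and $I\cap\Gamma=\emptyset$.
\begin{itemize}
\item[(i)] If $I$ is admissible, then on every compact interval $J\subset I$ there is $R\in C^2(J)$ with $R>0$ and $\M R<0$.
\item[(ii)] If $I$ is not admissible, then on some $[\alpha,\beta]\subset I$ there is an arch $R$ for which $\M R$ is a positive constant.
\item[(iii)] Let $R$ be an arch and $S$ a positive $C^2$ function on $[\alpha,\beta]\subset I$. It is impossible that $\M S\le0\le\M R$ with one of the two inequalities strict throughout.
\end{itemize}
\end{lemma}

\begin{proof}
The term $\M R-R''$ is continuous in $p$ and Lipschitz in $(R,R')$, locally uniformly in $p\in I$. Hence initial value problems for $\M R=s$ have unique solutions on $I$, which depend continuously on the constant $s$.

(i) Choose $\alpha\in I$ to the left of $J$ and prescribe $R(\alpha)=0$, $R'(\alpha)=1$. For $s=0$ the solution is positive on $J$, by admissibility. It stays so for small $s<0$.

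(ii) Take an arch with $\M R=0$. By uniqueness $R'(\alpha)>0>R'(\beta)$, so its continuation is negative just to the right of $\beta$. With the same data at $\alpha$ and small $s>0$, the solution still takes a negative value there. Replace $\beta$ by its first zero after $\alpha$.

(iii) Let $t>0$ be the maximum of $R/S$. At a maximum point, $R=tS$, $R'=tS'$ and $R''\le tS''$. Thus $\M R\le t\M S$ there.
\end{proof}

\subsection{Main results}\label{ss:main}
The first theorem makes no assumption on $X$.

\begin{theorem}{\textbf{(Non-uniqueness)}}\label{th:non}
Let $X$ be any real L\'evy process and let $I$ be an open interval that is not admissible. Then there is a periodic $I$-rate function with the following properties.
\begin{itemize}
\item[(i)] A solution of \eqref{sde} started at $x$ exists for all $x$ in a set of positive Lebesgue measure.
\item[(ii)] Whenever a solution started at $x$ exists, there are two solutions started at $x$, driven by the same $X$, whose laws differ.
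\end{itemize}
\end{theorem}

For the converse we adopt the following assumption.

\begin{enumerate}
\item[\textbf{[A]}] One of the following holds.
\begin{itemize}
\item[(a)] The set $\Gamma$ is empty or consists of one real point.
\item[(b)] The function $c$ is bounded on $[1,\infty)$, and $c(\lambda\xi)-c(\xi)\to0$ as $\xi\to\infty$ for every $\lambda>0$. Moreover, for some $K,y_0>0$,
\[
K^{-1}y^{-2}\,dy\le\Pi(dy)\le Ky^{-2}\,dy\qquad\text{on }\{0<|y|\le y_0\}.
\]
\end{itemize}
\end{enumerate}

Case (a) yields to a classical $L^2$ perturbation argument in the spirit of \cite{Tsu,TTW}. The substance lies in the critical case (b). There $\sigma=0$, and $\Gamma$ is a non-empty compact subset of the open upper half-plane.

\begin{theorem}{\textbf{(Existence and uniqueness)}}\label{th:wp}
Assume \textup{\textbf{[A]}}. Then \eqref{sde} is well posed on $I$ if and only if $I$ is admissible. In case \textup{(b)} a solution exists for every bounded Borel $\phi$ and every starting point, so the non-uniqueness in Theorem \ref{th:non} occurs at every starting point.
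\end{theorem}

\begin{corol}{\textbf{(Regularly varying exponents)}}\label{cor:rv}
Suppose that, for some real $\varrho$ and all $\lambda>0$, $\Psi(\lambda\xi)/\Psi(\xi)\to\lambda^\varrho$ as $\xi\to\infty$. Suppose also that $\Pi$ has a monotone density on $(-y_0,0)$ and on $(0,y_0)$ for some $y_0>0$. Then \eqref{sde} is well posed on $\R$ if and only if $\R$ is admissible.
\end{corol}

\begin{corol}{\textbf{(Symmetric processes)}}\label{cor:sym}
Let $X$ be symmetric, and let $\ell_-$ and $\ell_+$ be the lower and upper limits of $\Psi(\xi)/\xi$ as $\xi\to\infty$.
\begin{itemize}
\item[(i)] Condition \eqref{eq:threshold} is necessary for well-posedness on $\R$. Under \textup{\textbf{[A]}}, or under the hypotheses of Corollary \ref{cor:rv}, it is also sufficient.
\item[(ii)] Assume \textup{\textbf{[A]}(b)} and $\ell_+>\kappa_*\ell_-$. Then \eqref{sde} is well posed on $(-r,r)$ if and only if
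\[
r\le\ell_-\tan\left(\frac\pi4+\frac{\ell_+^2+\ell_-^2}{2(\ell_+^2-\ell_-^2)}\right).
\]
\end{itemize}
\end{corol}

The setting of \cite{CPRY} falls under the simpler case (a).

\begin{corol}{\textbf{(Spectrally negative processes)}}\label{cor:sn}
Let $X$ have no positive jumps. If $X$ has unbounded variation, then \eqref{sde} is well posed on $\R$. If $X$ has bounded variation and drift $c_0$, then \eqref{sde} is well posed on $I$ if and only if $c_0\notin I$.
\end{corol}

Theorems \ref{th:non} and \ref{th:wp} are proved in the next two sections, and the corollaries in Appendix \ref{app:cor}.

\section{Non-uniqueness for a general L\'evy process}\label{sec:non}

\subsection{Stationary measures}
Let $\phi$ be bounded, Borel and periodic. We call $\mu\in\mathcal P$ \textit{stationary} for $\phi$ if $\nu=\phi\mu$ satisfies
\begin{equation}\label{eq:stat}
\hat\nu(n)=c(n)\hat\mu(n),\qquad n\ge1.
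\end{equation}
Equivalently, $Lf-\phi f'$ has zero $\mu$-integral over a period for every smooth periodic $f$. The number $\hat\nu(0)$ is the \textit{mean rate} of $\mu$. The next lemma is proved in Appendix \ref{app:stat}.

\begin{lemma}\label{lem:two}
Suppose that $\phi$ has two stationary measures with different mean rates, at least one of which is absolutely continuous. Then $\phi$ has the properties \textup{(i)} and \textup{(ii)} of Theorem \ref{th:non}.
\end{lemma}

To construct such measures we need only one property of $\Psi$.

\begin{lemma}\label{lem:freq}
For each $z\in\Gamma$ there are integers $N_k\to\infty$ such that $c(N_k+m)\to z$ for every fixed $m\in\Z$.
\end{lemma}

\begin{proof}
We have
\[
\Psi(\xi)+\Psi(s)-\Psi(\xi+s)=\int(1-e^{i\xi y})(1-e^{isy})\,\Pi(dy)-\sigma^2\xi s.
\]
By the Cauchy--Schwarz inequality, this has modulus at most $2(\Re\Psi(\xi)\Re\Psi(s))^{1/2}$. If $c(\xi_k)\to z$, it follows that $\Psi(\xi_k+s)-\Psi(\xi_k)=O(\sqrt{\xi_k})$, uniformly for bounded $s$. Take $N_k=\lfloor\xi_k\rfloor$.
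\end{proof}

\subsection{Proof of Theorem \ref{th:non} for a real cluster point}
Let $z\in I\cap\Gamma$ and pick $p\in I\setminus\{z\}$. By Lemma \ref{lem:freq} we can choose positive integers $N_k$ with $N_{k+1}\ge4N_k$ and
\[
|c(n)-z|\le4^{-k}|p-z|\qquad\text{whenever }|n-N_k|\le N_1+\dots+N_{k-1}.
\]
The Riesz product $\mu_0=\prod_{k\ge1}(1+\cos N_kx)\in\mathcal P$ is singular \cite[Chapter V, \S7]{Zyg}. Its positive frequencies are the integers $N_k+\sum_{i<k}\epsilon_iN_i$ with $\epsilon_i\in\{-1,0,1\}$, of which there are $3^{k-1}$ for each $k$. Define
\[
\hat f(n)=\frac{c(n)-z}{p-c(n)}\,\hat\mu_0(n)
\]
at these frequencies, and $\hat f(n)=0$ at all other $n\ge1$. These coefficients are summable. Taking $\hat f(0)$ large, we obtain a positive continuous periodic function $f$.

Let $\phi=z$ on a periodic Lebesgue null set that carries $\mu_0$, and $\phi=p$ elsewhere. Lebesgue measure is stationary, with mean rate $p$. The measures $\mu=f\,dx+\mu_0$ and $\phi\mu=pf\,dx+z\mu_0$ satisfy \eqref{eq:stat}. After normalisation, $\mu$ is stationary with mean rate strictly between $z$ and $p$. Lemma \ref{lem:two} applies. \qed

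\subsection{Proof of Theorem \ref{th:non} for conjugate points}
Now suppose that $I\cap\Gamma=\emptyset$, and let $R$ be the arch on $[\alpha,\beta]$ from Lemma \ref{lem:sturm}(ii). For $S=(\rho_1,\nu_1,\rho_2,\nu_2)\in\R^4$ with $\rho_1,\rho_2>0$ write $B_j=\nu_j/\rho_j$, and for $B_1\in(\alpha,\beta)$ write $D=(B_2-B_1)/R(B_1)$. Consider the open set
\[
\OO=\{S:\ \rho_1,\rho_2>0,\ \alpha<B_1<\beta,\ 0<D<D_0\}.
\]
Since $R(\beta)=0$, we can take $D_0>0$ so small that $B_2<\beta$ on $\OO$. On $\OO$ define
\[
\Lambda(S)=\sum_{j=1}^2\big(\rho_j\log\rho_j-C_0\rho_jB_j^2\big)+\frac1{D_0-D},\qquad C_0=\operatorname{dist}(\Gamma,[\alpha,\beta])^{-2}.
\]

\begin{lemma}{\textbf{(Superharmonic directions)}}\label{lem:dir}
If $D_0$ is small enough, then for each $S\in\OO$ there are $z\in\Gamma$ and a vector $\mathbf A=(A_1,zA_1,A_2,zA_2)\in\mathbb C^4$ with $A_1\neq0$ such that the function $\zeta\mapsto\Lambda(S+\Re(\zeta\mathbf A))$ of a complex variable has negative Laplacian at $\zeta=0$.
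\end{lemma}

\begin{proof}
Write $\partial=\partial/\partial\zeta$. Along the plane in question, $\rho_j$ and $\nu_j$ are affine and $\partial\nu_j=z\,\partial\rho_j$. Hence $\partial B_j=(z-B_j)\partial\rho_j/\rho_j$, and $\partial\bar\partial(\rho_jB_j)=0$ gives
\[
\partial\bar\partial B_j=-g_z(B_j)|\partial B_j|^2.
\]
Moreover,
\[
\partial\bar\partial\big(\rho_j\log\rho_j-C_0\rho_jB_j^2\big)=\rho_j|\partial B_j|^2\big(|z-B_j|^{-2}-2C_0\big)\le0.
\]
Let $p=B_1(S)$ and choose $z\in\Gamma$ with $\M_zR(p)\ge\frac12\M R$. Choose $A_1,A_2$ so that $\partial B_1=1$ and $\partial B_2=1+DR'(p)$ at $\zeta=0$. Differentiating $B_2-B_1=DR(B_1)$ at $\zeta=0$, we get $\partial D=0$ and
\begin{align*}
R\,\partial\bar\partial D&=-g_z(p+DR)(1+DR')^2+g_z(p)-DR''+DR'g_z(p)\\
&=-D\,\M_zR(p)+O(D^2),
\end{align*}
where $R$ and its derivatives are evaluated at $p$. The remainder is uniform in $p$ and $z$, because $\Gamma$ is at positive distance from $[\alpha,\beta]$. So $\partial\bar\partial D<0$ if $D_0$ is small. As $\partial D=0$, this gives $\partial\bar\partial(D_0-D)^{-1}<0$.
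\end{proof}

Fix such a $D_0$ and a point $S_0=(1,p_1,1,p_2)\in\OO$. Note that $p_1<p_2$. Let $\mathcal X_0$ be the set of $\R^4$-valued trigonometric polynomials $S$ such that
\begin{itemize}
\item $S$ takes values in $\OO$ and has mean $S_0$;
\item $\hat\nu_j(n)=c(n)\hat\rho_j(n)$ for $n\ge1$ and $j=1,2$;
\item the mean of $\Lambda(S)$ is less than $\Lambda(S_0)+1$.
\end{itemize}
It contains the constant $S_0$. The means of $\rho_j\log\rho_j$ and of $(D_0-D)^{-1}$ are bounded on $\mathcal X_0$, and $|\nu_j|\le C\rho_j$. Thus $\mathcal X_0$ is uniformly integrable, and its weak closure $\mathcal X$ in $L^1(0,2\pi)$ is weakly compact. The weak topology on $\mathcal X$ is that of convergence of Fourier coefficients, so it is metrisable.

The identity map from $\mathcal X$ to $L^1$ with the norm topology is the pointwise limit of continuous maps, namely the Fej\'er means. By Baire's theorem it has a point of continuity $S$. Choose $S_k\in\mathcal X_0$ converging weakly to $S$. Then $S_k\to S$ in $L^1$, and we may assume convergence almost everywhere.

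\begin{lemma}\label{lem:bdry}
We have $S(x)\notin\OO$ for almost every $x$.
\end{lemma}

\begin{proof}
Let $S_*\in\OO$, take $z$ and $\mathbf A$ from Lemma \ref{lem:dir}, and let $\mathcal N_r$ be the open ball of radius $r$ about $S_*$. Since $\Lambda$ is $C^2$, there is $r>0$ such that $\overline{\mathcal N}_{3r}\subset\OO$ and the conclusion of Lemma \ref{lem:dir} holds throughout $\mathcal N_{3r}$ with the same $\mathbf A$. Rescale $\mathbf A$ so that $|\mathbf A|\le r$. By superharmonicity,
\begin{equation}\label{eq:mean}
\frac1{2\pi}\int_0^{2\pi}\Lambda\big(S'+t\Re(e^{i\theta}\mathbf A)\big)\,d\theta\le\Lambda(S'),\qquad S'\in\mathcal N_{2r},\ 0\le t\le1.
\end{equation}
Countably many of the balls $\mathcal N_r$ cover $\OO$. It therefore suffices to show that $\{S\in\mathcal N_r\}$ is a null set.

Let $\chi:\R^4\to[0,1]$ be continuous, equal to $1$ on $\mathcal N_r$ and supported in $\mathcal N_{2r}$. Fix $k$. The functions
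\[
x\mapsto S_k(x)+\chi(S_k(x))\Re(e^{-iNx}\mathbf A),\qquad N\ge1,
\]
take values in one compact subset of $\OO$. As $N\to\infty$, the mean of $\Lambda$ along them converges to the mean taken over $x$ and an independent phase. By \eqref{eq:mean}, the limit is at most the mean of $\Lambda(S_k)$.

Approximate $\chi(S_k)$ uniformly by a real trigonometric polynomial $Q$. For $N>\deg Q$, let $W_N$ be the trigonometric polynomial with mean zero whose $\rho_j$-components are $Q\Re(A_je^{-iNx})$ and which satisfies $\hat\nu_j(n)=c(n)\hat\rho_j(n)$ for $n\ge1$. Along the sequence given by Lemma \ref{lem:freq},
\[
W_N-Q\Re(e^{-iNx}\mathbf A)\to0\qquad\text{uniformly}.
\]
Choose first $Q$ close to $\chi(S_k)$ and then $N$ large. Then $\tilde S_k=S_k+W_N$ belongs to $\mathcal X_0$, the polynomial $W_N$ has no frequency of modulus at most $k$, and
\[
\|W_N\|_{L^1}\ge\tfrac14|A_1|\,\big|\{x\in[0,2\pi):S_k(x)\in\mathcal N_r\}\big|.
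\]
Now $\tilde S_k\to S$ weakly, and hence in $L^1$ by the choice of $S$. So the right-hand side above tends to zero as $k\to\infty$. Fatou's lemma shows that $\{S\in\mathcal N_r\}$ is null.
\end{proof}

Write $S=(\rho_1,\nu_1,\rho_2,\nu_2)$, so that $\alpha\rho_j\le\nu_j\le\beta\rho_j$. We claim that $B_1=B_2$ almost everywhere on $\{\rho_1\rho_2>0\}$. On this set $0\le B_2-B_1\le D_0R(B_1)$, which settles the points where $B_1\in\{\alpha,\beta\}$. At almost every other point, $D(S_k)\to D(S)\in\{0,D_0\}$ by Lemma \ref{lem:bdry}. The value $D_0$ occurs only on a null set, by Fatou's lemma applied to $(D_0-D(S_k))^{-1}$. This proves the claim.

Put $\phi=(\nu_1+\nu_2)/(\rho_1+\rho_2)$ where the denominator is positive, and $\phi=\alpha$ elsewhere. We may take $\phi$ Borel, periodic and with values in $[\alpha,\beta]$. By the claim, $\nu_j=\phi\rho_j$ almost everywhere for $j=1,2$. The linear constraints pass to weak limits. Hence $\rho_1\,dx$ and $\rho_2\,dx$ are stationary for $\phi$, with mean rates $p_1<p_2$. Lemma \ref{lem:two} completes the proof of Theorem \ref{th:non}. \qed

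\section{Theory for an admissible interval}\label{sec:unique}

In this section we prove Theorem \ref{th:wp}. Necessity follows from Theorem \ref{th:non}. So assume \textbf{[A]} and let $I$ be admissible. Fix a compact interval $J_0\subset I$, in which $\phi$ will take its values. Choose $s_0>0$ such that $J=J_0+[-s_0,s_0]\subset I$.

We first normalise $X$. In case (b) we delete the jumps of modulus greater than $y_0$. This changes $\Psi$ by a bounded function, so it affects neither $\Gamma$ nor \textbf{[A]}. In both cases we then replace $X(t)$, $U(t)$ and $\phi(x)$ by $\lambda X(t/\lambda)$, $\lambda U(t/\lambda)$ and $\phi(x/\lambda)$, with $\lambda$ large. This preserves the form of \eqref{sde} and turns $c(\xi)$ into $c(\lambda\xi)$. The symbols $X,\Psi,\Pi,L,c$ refer to the normalised process until Step 5 of Section \ref{ss:sde}, where the deleted jumps are restored.

\subsection{Resolvent measures}
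For $q\in(0,1]$ put $c_q(\xi)=c(\xi)+iq/\xi$. Let $\K$ be the set of pairs $(\mu,\nu)$ of periodic measures such that $\mu\in\mathcal P$, $\nu$ has a $J$-valued density with respect to $\mu$, and
\begin{equation}\label{eq:res}
\hat\nu(n)=c_q(n)\hat\mu(n),\qquad n\ge1.
\end{equation}
Such pairs arise as follows. Consider an adapted process
\begin{equation}\label{eq:V}
V(t)=V(0)+X(t)-\int_0^tb(s)\,ds,
\end{equation}
where $b$ is progressively measurable with values in $J$, and $V(0)$ is uniform modulo $2\pi$. Let $\eq$ be an independent exponential time of rate $q$. Define $\mu$ and $\nu$ by
\[
\hat\mu(n)=\e\big[e^{inV(\eq)}\big],\qquad\hat\nu(n)=\e\big[b(\eq)e^{inV(\eq)}\big].
\]
It\^o's formula gives $(q+\Psi(n))\hat\mu(n)+in\hat\nu(n)=0$ for $n\ne0$. Hence $(\mu,\nu)\in\K$.

\begin{prop}\label{prop:key}
For large $\lambda$ and small $q$ the following statements hold.
\begin{itemize}
\item[(i)] There is a non-decreasing function $\omega$ with $\omega(0+)=0$ such that $\mu(A)\le2\pi\omega(|A|)$ for all $(\mu,\nu)\in\K$ and all Borel sets $A\subset[0,2\pi)$.
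\item[(ii)] For each periodic Borel function $\phi:\R\to J$ there is at most one $\mu$ with $(\mu,\phi\mu)\in\K$.
\end{itemize}
In case \textup{(b)}, statement \textup{(i)} does not require admissibility.
\end{prop}

Let $P_y(x)=y/(\pi(x^2+y^2))$ be the Poisson kernel. For $(\mu,\nu)\in\K$ we write
\[
u(x,y)=(P_y*\mu)(x),\qquad v(x,y)=(P_y*\nu)(x),\qquad B=v/u\in J.
\]

\begin{proof}[Proof of Proposition \ref{prop:key} in case \textup{(a)}]
Write $J=[p-r,p+r]$. The set $\Gamma$ misses the closed disc with diameter $J$. So for large $\lambda$ and small $q$ there is $r'>r$ with $|c_q(n)-p|\ge r'$ for all $n\ge1$. By Parseval's identity, in $L^2(0,2\pi)$ at a fixed height $y$,
\[
r'\|u-1\|_{2}\le\|v-pu\|_2\le r\|u\|_2.
\]
Hence the measures $\mu$ have densities that are bounded in $L^2$, which gives (i). Two densities as in (ii) satisfy $r'\|\rho_1-\rho_2\|_2\le\|(\phi-p)(\rho_1-\rho_2)\|_2\le r\|\rho_1-\rho_2\|_2$, so they coincide.
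\end{proof}

\subsection{Harmonic extensions in the critical case}\label{ss:harm}
Assume (b). Choose a compact neighbourhood $\Gamma'$ of $\Gamma$ in the open upper half-plane. For the proof of (ii), take $R$ from Lemma \ref{lem:sturm}(i) and choose $\Gamma'$ so small that
\begin{equation}\label{eq:super}
\max_{z\in\Gamma',\,p\in J}\M_zR(p)<0.
\end{equation}
The convergence in \textbf{[A]}(b) is locally uniform in the dilation factor, by the uniform convergence theorem \cite[Theorem 1.2.1]{BGT}. So, given $\eps\in(0,1)$, for large $\lambda$ and small $q$ we have
\begin{gather}
\Pi(dy)\le Ky^{-2}dy\ \text{ on }\R,\qquad\Pi(dy)\ge K^{-1}y^{-2}dy\ \text{ on }[-11,11],\label{eq:N1}\\
c_q(\xi)\in\Gamma'\quad\text{and}\quad|c_q(\xi)-c_q(\xi')|\le\eps\qquad\text{for }\tfrac12\le\xi\le\xi'\le2\xi.\label{eq:N2}
\end{gather}
Below, constants $C$ depend only on $K,\Gamma',J$ and $R$. In particular they do not depend on $\eps$, which will be chosen last.

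Points of the upper half-plane are written $w=x+iy$. For real $f$ we regard $\nabla f=f_x+if_y$ as a complex number, and put $\nabla f\cdot\nabla g=\Re(\nabla f\,\overline{\nabla g})$. By \eqref{eq:res},
\begin{equation}\label{eq:series}
\nabla u=-2i\sum_{n\ge1}n\hat\mu(n)e^{-inx-ny},\qquad\nabla v=-2i\sum_{n\ge1}nc_q(n)\hat\mu(n)e^{-inx-ny}.
\end{equation}
We freeze the multiplier at frequency $1/y$ by setting
\[
z=z(y)=c_q(1\vee y^{-1}),\qquad a=\frac{\nabla u}u,\qquad E_0=\frac{\nabla v-z\nabla u}u.
\]
Then $|z-B|\ge1/C$ and
\begin{equation}\label{eq:gradB}
\nabla B=(z-B)a+E_0.
\end{equation}

Let $G(w_0,w)=\frac1{2\pi}\log\big|\frac{w-\bar w_0}{w-w_0}\big|$ be the Green function of the half-plane. Define
\[
\LL f=\frac{\Delta(uf)}u,\qquad\G f(w_0)=\frac1{u(w_0)}\iint G(w_0,w)u(w)f(w)\,dx\,dy,\qquad\|f\|=\sup\big(\G|f|^2\big)^{1/2}.
\]
The operator $\LL=\Delta+2a\cdot\nabla$ annihilates every quotient of a harmonic function by $u$. The quantity $\|\cdot\|$ satisfies the triangle inequality, and $\G|fg|\le\|f\|\|g\|$.

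We use Green's formula in the following form. Suppose that $\mu=\rho\,dx$. Let $f$ be bounded, $C^2$ and periodic in $x$, with $\LL f=O(e^{-y})$ as $y\to\infty$ and $\G(\LL f)^-<\infty$. If $f(x,y)\to f^*(x)$ as $y\downarrow0$ for $\mu$-almost every $x$, then
\begin{equation}\label{eq:green}
f+\G\LL f=\frac{P_y*(f^*\mu)}{u}.
\end{equation}
To see this, apply the classical formula to $uf$ on $\{y>s\}$ and let $s\downarrow0$. The Green functions increase to $G$, and $(uf)(\cdot,s)\to\rho f^*$ in $L^1(0,2\pi)$.

The error $E_0$ is controlled by the next lemma, whose proof is in Appendix \ref{app:err}. For $y>0$ and integers $j\ge0$ put $Y_j=2^{j-1}y$ and $d_j(s)=2^j(1+|s|/Y_j)$.

\begin{lemma}{\textbf{(Error term)}}\label{lem:err}
There are $\eta>0$, depending only on $K,\Gamma',J$, and kernels $k_{j,y}$ satisfying
\[
|k_{j,y}(s)|\le C\eps^\eta d_j(s)^{2\eta}P_{Y_j}(s),
\]
such that the following statements hold for all $(\mu,\nu)\in\K$.
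\begin{itemize}
\item[(i)] We have
\[
(\nabla v-z\nabla u)(x,y)=\sum_{j\ge0}\int_\R k_{j,y}(x-x')\nabla u(x',Y_j)\,dx'.
\]
\item[(ii)] For all measurable $f\ge0$ we have $\|Tf\|\le C\|f\|$, where
\[
Tf(x,y)=\frac1{u(x,y)}\sum_{j\ge0}\int_\R d_j(x-x')^{3\eta}P_{Y_j}(x-x')\,(uf)(x',Y_j)\,dx'.
\]
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:key}\textup{(i)} in case \textup{(b)}]
The class $\K$ is invariant under convolution with $P_s$. Consider first a pair that has been smoothed in this way, so that $\mu$ has a smooth positive density $\rho$. Then $a=O(e^{-y})$ and $\int G(w_0,x+iy)\,dx\le y$, so $\|a\|<\infty$. Formula \eqref{eq:green} with $f=B^2$ gives $\|\nabla B\|\le C$. Lemma \ref{lem:err} gives $\|E_0\|\le C\eps^\eta\|a\|$. By \eqref{eq:gradB}, $\|a\|\le C+C\eps^\eta\|a\|$. For small $\eps$ we conclude that
\begin{equation}\label{eq:apriori}
\|\nabla B\|\le C,\qquad\|a\|\le C,\qquad\|E_0\|\le C\eps^\eta.
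\end{equation}
Now use \eqref{eq:green} with $f=\log u$, for which $\LL f=|a|^2$, and let $y\to\infty$. This yields $\int_0^{2\pi}\rho\log\rho\,dx\le C$. The smoothed densities are thus uniformly integrable, and (i) follows on letting $s\downarrow0$. By Fatou's lemma, \eqref{eq:apriori} holds for all pairs in $\K$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}\textup{(ii)} in case \textup{(b)}]
Let $(\mu_j,\phi\mu_j)\in\K$ for $j=1,2$. We use the notation above for $\mu=(\mu_1+\mu_2)/2$ and $\nu=\phi\mu$. By (i), $\mu$ is absolutely continuous. Write $\mu_1=h^*\mu$ with $0\le h^*\le2$. Let $u_1$ and $v_1$ be the Poisson integrals of $\mu_1$ and $\phi\mu_1$, and put
\[
h=\frac{u_1}u,\qquad\delta=\frac{v_1}u-Bh,\qquad H=\|\nabla h\|,\qquad M=\sup|\delta|<\infty.
\]
By Fatou's theorem on Poisson integrals, $h\to h^*$ and $\delta\to0$ at $\mu$-almost every boundary point. The second limit is where we use that the two measures share the same $\phi$. Also
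\begin{equation}\label{eq:Ldelta}
\LL B=\LL h=0,\qquad\LL\delta=-2\nabla B\cdot\nabla h.
\end{equation}

\textit{Step 1: $H\le CM$.} Formula \eqref{eq:green} with $f=h^2$ gives
\[
2\G|\nabla h|^2(w)=\frac1{u(w)}\int P_y(x-x')\big(h^*(x')-h(w)\big)^2\mu(dx').
\]
Thus $H<\infty$. We have $u\nabla h=\int\nabla P_y(x-x')(h^*(x')-h(w))\,\mu(dx')$ and $|\nabla P_y|=P_y/y$. So the Cauchy--Schwarz inequality gives $y|\nabla h|\le\sqrt2H$, which means that $h$ is Lipschitz in the hyperbolic metric. For $w'=x'+iY_j$ it follows that
\[
|h(w')-h(w)|\le CH\big(1+\log d_j(x-x')\big)\le CHd_j(x-x')^\eta.
\]
Let $E_1=(\nabla v_1-z\nabla u_1)/u-hE_0$. Apply Lemma \ref{lem:err}(i) to both $\mu_1$ and $\mu$, and note that
\[
\nabla u_1(w')-h(w)\nabla u(w')=u(w')\big[\nabla h(w')+(h(w')-h(w))a(w')\big].
\]
We obtain $|E_1|\le C\eps^\eta(T|\nabla h|+H\,T|a|)$. By Lemma \ref{lem:err}(ii) and \eqref{eq:apriori},
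\begin{equation}\label{eq:E1}
\|E_1\|\le C\eps^\eta H.
\end{equation}
Differentiating $\delta$ and using \eqref{eq:gradB}, we find
\begin{equation}\label{eq:graddelta}
\nabla\delta=(z-B)\nabla h-\delta a+E_1.
\end{equation}
By \eqref{eq:Ldelta}, $\LL\delta^2\ge2|\nabla\delta|^2-4M|\nabla B||\nabla h|$. Since $\delta$ has boundary value zero, \eqref{eq:green} gives $\|\nabla\delta\|^2\le CMH$. Then \eqref{eq:graddelta} yields $H\le C(\sqrt{MH}+M+\eps^\eta H)$. For small $\eps$ this proves $H\le CM$.

\textit{Step 2: $M=0$.} Eliminating $a$ between \eqref{eq:gradB} and \eqref{eq:graddelta} gives
\begin{equation}\label{eq:gradh}
\nabla h=\frac{\nabla\delta}{z-B}+\frac{\delta\,\nabla B}{(z-B)^2}+E_2,\qquad E_2=-\frac{E_1}{z-B}-\frac{\delta E_0}{(z-B)^2}.
\end{equation}
By \eqref{eq:apriori}, \eqref{eq:E1} and Step 1, $\|E_2\|\le C\eps^\eta M$. Put $D=\delta/R(B)$. With $R$ and its derivatives evaluated at $B$, we have $\nabla\delta=R\nabla D+DR'\nabla B$ and
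\[
\LL\delta=R\,\LL D+DR''|\nabla B|^2+2R'\,\nabla B\cdot\nabla D.
\]
On the other hand, by \eqref{eq:Ldelta} and \eqref{eq:gradh},
\[
\LL\delta=-D\big(g_z(B)R'+g_z'(B)R\big)|\nabla B|^2-2\Re\left[\overline{\nabla B}\left(\frac{R\,\nabla D}{z-B}+E_2\right)\right].
\]
Comparing the two expressions, we obtain
\[
\big|R\,\LL D+D\,\M_zR(B)\,|\nabla B|^2\big|\le C|\nabla B|\big(|\nabla D|+|E_2|\big).
\]
Hence, by \eqref{eq:super}, for every even integer $m\ge2$,
\begin{align*}
\frac1m\LL D^m\ge{}&D^{m-2}\Big[C^{-1}D^2|\nabla B|^2-C|D||\nabla B||\nabla D|+(m-1)|\nabla D|^2\Big]\\
&-C|D|^{m-1}|\nabla B||E_2|.
\end{align*}
Fix $m$, independently of $\eps$, so large that the bracket is non-negative. The function $D^m$ has boundary value zero. By \eqref{eq:green},
\[
D^m\le CM^{m-1}\|\nabla B\|\,\|E_2\|\le C\eps^\eta M^m.
\]
Taking the supremum gives $M^m\le C\eps^\eta M^m$, so $M=0$ if $\eps$ is small.

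By Step 1, $h$ is constant. Since $\hat\mu_1(0)=\hat\mu(0)$, the constant is $1$, and $\mu_1=\mu_2$.
\end{proof}

\subsection{Existence and pathwise uniqueness}\label{ss:sde}
We now deduce Theorem \ref{th:wp}. Fix $\lambda$ and $q$ as in Proposition \ref{prop:key}. Enlarge $\mathcal F_0$ by an independent variable $\vartheta$ that is uniform on $(-\pi,\pi)$. In Steps 2--4, $\phi$ is periodic with values in $J_0$.

\textit{Step 1: an occupation estimate.} Let $V$ have the form \eqref{eq:V} with $b$ taking values in $J_0$ and an arbitrary initial value, and take $\vartheta$ independent of $V$. The process $V(t)+\operatorname{sgn}(\vartheta)(|\vartheta|-s_0t)^+$ has the form \eqref{eq:V} with a $J$-valued rate and an initial value that is uniform modulo $2\pi$. It equals $V(t)$ when $|\vartheta|\le s_0t$. By Proposition \ref{prop:key}(i), for every Borel set $A\subset\R$,
\begin{equation}\label{eq:krylov}
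\e\Big[\ind_{A+2\pi\Z}(V(\eq))\min(1,s_0\eq/\pi)\Big]\le\omega(|A|).
\end{equation}
So the expected time spent in $A+2\pi\Z$ before a fixed horizon tends to zero with $|A|$, uniformly in $V$.

\textit{Step 2: continuity in the starting point.} For a periodic Lipschitz function $g:\R\to J_0$, let $U_g^x$ be the solution with rate function $g$ started at $x$. We claim that
\begin{equation}\label{eq:equi}
\e\big|U_g^{x'}(\eq)-U_g^x(\eq)\big|\le2\pi\omega(x'-x),\qquad0\le x'-x\le2\pi.
\end{equation}
For fixed $t$, the map $x\mapsto U_g^x(t)$ is an increasing homeomorphism that commutes with translation by $2\pi$. Put $\check g(x)=g(-x)$. The process $s\mapsto-U_g^x((t-s)-)$ solves \eqref{sde} with rate function $\check g$ and noise $X(t)-X((t-s)-)$, which has the law of $X$ on $[0,t]$. Hence the inverse homeomorphism has the law of $y\mapsto-U_{\check g}^{-y}(t)$. By Fubini's theorem,
\begin{align*}
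\e\big[U_g^{x'}(t)-U_g^x(t)\big]&=\int_\R\p\big(-U_{\check g}^y(t)\in[x,x')\big)\,dy\\
&=2\pi\,\p\big(-U_{\check g}^\vartheta(t)\in[x,x')+2\pi\Z\big).
\end{align*}
Now put $t=\eq$ and apply Proposition \ref{prop:key}(i).

\textit{Step 3: existence.} Let $m(g)=\e[g(U_g^\vartheta(\eq))]$. Suppose that $g_k\to\phi$ almost everywhere, and let $\rho_k$ be the density of $U_{g_k}^\vartheta(\eq)$ modulo $2\pi$. By Proposition \ref{prop:key}(i), every subsequence of $(\rho_k)$ has a further subsequence that converges weakly in $L^1$ to some $\rho$. Along it, $g_k\rho_k\to\phi\rho$ weakly, by Egorov's theorem. Thus $(\rho\,dx,\phi\rho\,dx)\in\K$, and $\rho$ is unique by Proposition \ref{prop:key}(ii). So $m(g_k)$ converges to a limit that depends only on $\phi$.

Choose periodic Lipschitz functions $\phi_k:\R\to J_0$ with $\phi_k\to\phi$ almost everywhere. By comparison of ordinary differential equations, $U_{\phi_k}^x$ and $U_{\phi_l}^x$ lie between $U_{\phi_k\vee\phi_l}^x$ and $U_{\phi_k\wedge\phi_l}^x$. Therefore
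\[
\frac1{2\pi}\int_{-\pi}^\pi\e\big|U_{\phi_k}^x(\eq)-U_{\phi_l}^x(\eq)\big|\,dx\le\frac{m(\phi_k\vee\phi_l)-m(\phi_k\wedge\phi_l)}q\longrightarrow0
\]
as $k,l\to\infty$. The integrands are periodic and, by \eqref{eq:equi}, equicontinuous. Hence they tend to zero uniformly in $x$. The differences $U_{\phi_k}^x-U_{\phi_l}^x$ are uniformly Lipschitz in time. It follows that, for every $\mathcal F_0$-measurable $\zeta$, the processes $U_{\phi_k}^\zeta$ converge in probability, locally uniformly in time. The limit $U^\zeta$ is adapted and has the form \eqref{eq:V} with a $J_0$-valued rate.

By \eqref{eq:krylov} and Egorov's theorem, both
\[
\sup_{k\ge l}\e\int_0^t|\phi_k-\phi_l|(U_{\phi_k}^\zeta(s))\,ds\qquad\text{and}\qquad\e\int_0^t|\phi-\phi_l|(U^\zeta(s))\,ds
\]
tend to zero as $l\to\infty$. Since $\phi_l$ is continuous, we can pass to the limit in the equation. Thus $U^\zeta$ solves \eqref{sde}.

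\textit{Step 4: uniqueness.} Let $U$ be any solution with $U(0)=\zeta$. Take $\vartheta$ independent of $(U,X)$ and put $V=U^{\zeta+\vartheta}$. Let $V'=V\wedge U$ on $\{\vartheta<0\}$ and $V'=V$ otherwise. Both $V$ and $V'$ are solutions with initial value $\zeta+\vartheta$, which is uniform modulo $2\pi$. By Proposition \ref{prop:key}(ii),
\[
q\,\e\big[V(\eq)-V'(\eq)\big]=\e\big[\phi(V'(\eq))\big]-\e\big[\phi(V(\eq))\big]=0.
\]
As $V'\le V$, the two processes coincide. So $V\le U$ on $\{\vartheta<0\}$, and in the same way $V\ge U$ on $\{\vartheta>0\}$. Condition on $0<\vartheta<r$ and on $-r<\vartheta<0$ in turn. By independence, \eqref{eq:equi} and Fatou's lemma,
\[
\e\big[(U(\eq)-U^\zeta(\eq))^\pm\big]\le2\pi\omega(r).
\]
Letting $r\downarrow0$ gives $U=U^\zeta$.

\textit{Step 5: localisation.} Restore the deleted jumps, which have modulus greater than $11$ after rescaling, and let $\phi:\R\to J_0$ be any Borel function. Put $\tau_0=0$ and
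\[
\tau_{n+1}=\inf\big\{t>\tau_n:\ |X(t)-X(\tau_n)|+(t-\tau_n)(1+\sup|\phi|)\ge1\big\}.
\]
These stopping times tend to infinity, because $X$ is c\`adl\`ag. No deleted jump occurs in $(\tau_n,\tau_{n+1})$. On the event $\lfloor U(\tau_n)\rfloor=k$, any solution stays in $(k-\pi,k+\pi)$ during $[\tau_n,\tau_{n+1})$, and there $\phi$ agrees with a periodic function. Apply Steps 3 and 4 to that function and the shifted filtration. They give existence and uniqueness on $[\tau_n,\tau_{n+1})$, since a solution of the periodic equation up to a stopping time can be continued by Step 3. The value at $\tau_{n+1}$ is determined by the continuity of $U-X$. Induction on $n$ proves well-posedness on $I$.

\textit{Step 6: existence in case \textup{(b)} without admissibility.} Let $\phi$ be bounded and Borel, with values in $J_0$. Proposition \ref{prop:key}(i) and \eqref{eq:krylov} remain valid. Take Lipschitz functions $\phi_k:\R\to J_0$ converging to $\phi$ almost everywhere, and let $U_k$ be the corresponding solutions started at $x$. Let $X^1$ be the compound Poisson process of deleted jumps, and include its whole path in $\mathcal F_0$. Apply \eqref{eq:krylov} to $U_k-X^1$, shifted by each of the successive values of $X^1$. This shows that $\sup_k\e\int_0^t\ind_A(U_k(s))\,ds\to0$ as $|A|\to0$.

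The pairs $(X,U_k-X)$ are tight. In a weak limit $(X,U-X)$, the process $X$ is L\'evy in the joint filtration. The occupation bound passes to $U$ for open sets, and hence for all Borel sets. Egorov's theorem on bounded intervals now shows, as at the end of Step 3, that $U$ solves \eqref{sde}. This completes the proof of Theorem \ref{th:wp}. \qed

\begin{example}[Oscillating Cauchy type noise]\label{ex:loglog}
For $A>1$, let $X_A$ be the symmetric pure jump process with L\'evy density
\[
\frac{A+\sin\log\log(1/|y|)}{y^2}\quad\text{for }0<|y|<e^{-1},\qquad\frac1{y^2}\quad\text{for }|y|\ge e^{-1}.
\]
By dominated convergence, $\Psi(\xi)/\xi=\pi(A+\sin\log\log\xi)+o(1)$. So \textbf{[A]}(b) holds and $\ell_\pm=\pi(A\pm1)$. By Corollary \ref{cor:sym}, equation \eqref{sde} is well posed for all bounded Borel rate functions if and only if
\[
A+A^{-1}\ge\pi.
\]
The Cauchy process with L\'evy density $y^{-2}$ has $\ell_-=\ell_+$, so it gives well-posedness. Adding an independent symmetric L\'evy process produces $X_2$. For this noise some bounded Borel rate function has several solutions from every starting point, although every bounded continuous one has a unique solution \cite{TTW}. Adding a further independent process produces $X_3$, and well-posedness returns.
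\end{example}

\appendix

\section{Proofs for Section \ref{ss:main}}\label{app:cor}

\subsection{An explicit solution of equation \eqref{eq:jacobi}}\label{app:explicit}
Admissibility is unchanged if $\Gamma$ and $I$ are mapped by the same increasing real affine map. Let $\Gamma=i[1,\kappa]$ with $\kappa_*\le\kappa<\infty$, and put
\[
\theta=\frac\pi4+\frac{\kappa^2+1}{2(\kappa^2-1)}\le\frac\pi2.
\]
Equality holds exactly when $\kappa=\kappa_*$. Define
\begin{equation}\label{eq:explicit}
R(p)=\begin{cases}\dfrac{\kappa^2+p^2}{\kappa^2-1},&|p|\le1,\\[2mm](1+p^2)(\theta-\arctan|p|),&1\le|p|<\tan\theta.\end{cases}
\end{equation}
At $p=1$ both expressions have value $(\kappa^2+1)/(\kappa^2-1)$, and first and second derivative $2/(\kappa^2-1)$. So $R$ is $C^2$ and positive. We claim that $\M R=0$.

Since $\M_zR=(R'+g_zR)'$, we have $\M_{i\kappa}R=0$ for $|p|\le1$ and $\M_iR=0$ for $|p|\ge1$. With $s_\ell=(p^2+\ell^2)^{-1}$,
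\[
\M_{i\ell}R=R''-2s_\ell(pR'+R)+4p^2s_\ell^2R.
\]
This is convex in $s_\ell$, so $\M R=\max(\M_iR,\M_{i\kappa}R)$. Furthermore,
\[
\M_iR-\M_{i\kappa}R=2(s_1-s_\kappa)R\,F,\qquad F=2p^2(s_1+s_\kappa)-1-\frac{pR'}R.
\]
For $|p|\le1$ we have $F=(p^2-1)/(p^2+1)\le0$. For $p\ge1$ we have
\[
F=\frac{p^2-\kappa^2}{p^2+\kappa^2}+\frac pR.
\]
This vanishes at $p=1$. It is increasing, because $\theta-\arctan p\le1/p$ implies
\[
R-pR'=p-(p^2-1)(\theta-\arctan p)>0.
\]
As $F$ is even, the claim follows.

By Lemma \ref{lem:sturm}(ii) and (iii), the interval $(-\tan\theta,\tan\theta)$ is admissible. If $\kappa>\kappa_*$, its endpoints are finite and conjugate. If $\Gamma=i[1,\kappa]$ with $\kappa\le\kappa_*$, the function \eqref{eq:explicit} built from $\kappa_*$ satisfies $\M R\le0$ on $\R$, so $\R$ is admissible.

Finally, \emph{if $\Gamma$ is any unbounded set, then $\R$ is not admissible}. We may assume that $\Gamma$ has no real point and, after an affine map, that $i\in\Gamma$. Letting $z\to\infty$ in $\Gamma$ shows that $\M R\ge\max(R'',\M_iR)$. Take the limit $\kappa\to\infty$ of \eqref{eq:explicit}, so that $R=1$ on $[-1,1]$ and $\theta=\pi/4+1/2<\pi/2$. This is an arch with $\M R\ge0$. Lemma \ref{lem:sturm}(i) and (iii) then exclude admissibility.

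\subsection{Proof of Corollary \ref{cor:rv}}
By Theorems \ref{th:non} and \ref{th:wp}, it suffices to verify \textbf{[A]} when $\R$ is admissible. We may assume $\Gamma\ne\emptyset$. The set $\Gamma$ is bounded by Section \ref{app:explicit}, so it is a compact subset of the open upper half-plane. If $c$ were unbounded at infinity, then by continuity $\Gamma$ would contain points of every large modulus. Hence $c$ is bounded, and $|\Psi(\xi)|$ is comparable to $\xi$ for large $\xi$. This forces $\varrho=1$, and so $c(\lambda\xi)-c(\xi)\to0$.

Let $f$ be the L\'evy density. Any sequence $\lambda_k\to\infty$ has a subsequence along which $c(\lambda_k)\to z\in\Gamma$. The exponent of $\lambda_kX(\cdot/\lambda_k)$ at $\xi>0$ then tends to $-iz\xi$. This is the exponent of a Cauchy process with drift, whose L\'evy density is $\Im z/(\pi y^2)$. The L\'evy measures converge vaguely away from the origin \cite[Theorem 8.7]{Sato}. Their densities $\lambda_k^{-2}f(y/\lambda_k)$ are monotone on each side, so they converge at $y=\pm1$. Thus every cluster value of $y^2f(y)$ as $y\to0$ has the form $\Im z/\pi$ with $z\in\Gamma$. This gives \textbf{[A]}(b). \qed

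\subsection{Proof of Corollary \ref{cor:sym}}
Here $c$ is continuous and purely imaginary, so $\Gamma=\{i\ell:\ \ell_-\le\ell\le\ell_+,\ \ell<\infty\}$. This set is empty if $\ell_-=\infty$, contains $0$ if $\ell_-=0$, and is unbounded if $\ell_-<\ell_+=\infty$. In the remaining case divide by $\ell_-$. By Section \ref{app:explicit}, $\R$ is admissible exactly under \eqref{eq:threshold}. For $\ell_+>\kappa_*\ell_-$, the interval $(-r,r)$ is admissible exactly when $r\le\ell_-\tan\theta$, with $\kappa=\ell_+/\ell_-$. Apply Theorems \ref{th:non} and \ref{th:wp} and Corollary \ref{cor:rv}. \qed

\subsection{Proof of Corollary \ref{cor:sn}}
If $\sigma>0$, then $\Im c(\xi)\to\infty$. In general,
\[
\Re c(\xi)=\gamma+\int_{[-1,0)}\Big(|y|-\frac{\sin\xi|y|}\xi\Big)\Pi(dy)+o(1).
\]
If $\int_{[-1,0)}|y|\,\Pi(dy)=\infty$, this tends to infinity by Fatou's lemma. So $\Gamma=\emptyset$ in the case of unbounded variation. In the case of bounded variation, dominated convergence gives $\Gamma=\{c_0\}$. The solutions of \eqref{eq:jacobi} are then the quadratic polynomials that vanish at $c_0$, so there are no conjugate points. Theorem \ref{th:wp} applies. \qed

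\section{Proofs for Section \ref{sec:non}}\label{app:stat}

\subsection{Proof of Lemma \ref{lem:two}}
We first attach a solution to a stationary measure $\mu$, by the smoothing argument used for superposition principles \cite{Fig}. Put $\rho_k=P_{1/k}*\mu$ and $\phi_k=(P_{1/k}*(\phi\mu))/\rho_k$. These functions are smooth and periodic, $|\phi_k|\le\sup|\phi|$, and $\rho_k\,dx$ is stationary for $\phi_k$. The semigroup of \eqref{sde} with rate function $\phi_k$ preserves smooth periodic functions. Therefore $\rho_k\,dx$ is invariant for it modulo $2\pi$.

Let $V^k$ be the solution with rate function $\phi_k$ and initial law $\rho_k\,dx/2\pi$ on a prescribed closed interval of length $2\pi$. The processes $V^k-X$ are uniformly Lipschitz, so the pairs $(X,V^k-X)$ are tight. Let $(X,V-X)$ be a weak limit point. Then $X$ is L\'evy in the joint filtration, and $V(t)$ has law $\mu$ modulo $2\pi$ for every $t$.

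For continuous periodic $f$,
\[
(\phi_k-f)\rho_k=P_{1/k}*((\phi-f)\mu)+\big[P_{1/k}*(f\mu)-f\rho_k\big],
\]
and the bracket tends to zero in $L^1(0,2\pi)$. Passing to the limit in the equation for $V^k$, we get
\[
\e\Big|V(t)-V(0)-X(t)+\int_0^tf(V(s))\,ds\Big|\le\frac t{2\pi}\int_{[0,2\pi)}|\phi-f|\,d\mu.
\]
The right-hand side also equals $\e\int_0^t|\phi-f|(V(s))\,ds$, and it can be made arbitrarily small. So $V$ solves \eqref{sde}. Conditioning on $V(0)$ gives a solution from $\mu$-almost every point. For the absolutely continuous stationary measure, this proves (i).

For (ii), let $U$ be a solution started at $x$, and let $\mu_1,\mu_2$ have mean rates $p_1<p_2$. Carry out the construction for both measures on an extension of the space that carries $U$. Use the same noise, and independent initial values in $[x-2\pi,x]$ and $[x,x+2\pi]$ respectively. A joint weak limit gives solutions $U,V_1,V_2$ driven by one process $X$, with $V_1(0)\le x\le V_2(0)$. Then $U^+=U\vee V_1$ and $U^-=U\wedge V_2$ are solutions started at $x$. Since $U^+\ge V_1$ and $U^-\le V_2$, the equation gives
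\[
\e\int_0^t\phi(U^+(s))\,ds\le p_1t+2\pi,\qquad\e\int_0^t\phi(U^-(s))\,ds\ge p_2t-2\pi.
\]
For large $t$ these expectations differ, and so do the laws of $U^+$ and $U^-$. \qed

\section{Proofs for Section \ref{ss:harm}}\label{app:err}

For $Y>0$ let $L_Y$ be the generator of $X(Y\cdot)/Y$, whose exponent is $\Psi_Y(t)=Y\Psi(t/Y)$. Then $L[f(\cdot/Y)]=Y^{-1}(L_Yf)(\cdot/Y)$ and
\[
L_Yf=\gamma_Yf'+\int\big(f(\cdot+s)-f-sf'\ind_{\{|s|\le1\}}\big)\Pi_Y(ds),\qquad\Pi_Y(ds)\le Ks^{-2}ds.
\]
We have
\begin{equation}\label{eq:gammaY}
|\gamma_Y|\le C(1+Y).
\end{equation}
For $Y\le2$ this follows from $|\Psi_Y(1)|=|c(1/Y)|\le C$, which holds by \eqref{eq:N2}. For $Y>2$ it follows from $|\gamma_Y-\gamma_1|\le2K\log Y$.

\subsection{Vertical growth}
We show that there is $\eta\in(0,1/8)$ such that, for all pairs in $\K$,
\begin{equation}\label{eq:growth}
u(x,Y)\le C(Y/y)^{1-8\eta}u(x,y),\qquad Y\ge y/2.
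\end{equation}
By \eqref{eq:res} and periodisation, every non-negative $f\in C_c^\infty(\R)$ satisfies
\begin{equation}\label{eq:test}
\int_\R(Lf-qf)\,d\mu-\int_\R f'\,d\nu=-q\int_\R f\,dx\le0.
\end{equation}
Let $y\le1$ and take $f(x')=f_0((x'-x)/y)$, where $f_0\ge0$ is a fixed non-zero smooth function supported in $[-1,1]$. Then $|Lf|+qf+|f'|\le C/y$ everywhere, and $Lf\ge0$ outside the support of $f$. By the lower bound in \eqref{eq:N1}, $Lf(x')\ge C^{-1}P_y(x-x')$ when $2y\le|x'-x|\le10$. So \eqref{eq:test} gives
\[
\int_{2y\le|x'-x|\le10}P_y(x-x')\,\mu(dx')\le\frac Cy\mu([x-2y,x+2y]).
\]
The left-hand side is at least $y/C$, because the domain contains a full period. The integral over $|x'-x|>10$ is at most $Cy$. Hence
\[
u(x,y)\le\frac Cy\mu([x-2y,x+2y])\le C\int\frac{2y^2P_y(x-x')}{(x-x')^2+y^2}\,\mu(dx')=C\,(u-yu_y)(x,y).
\]
Thus $yu_y\le(1-8\eta)u$ for $y\le1$, with a suitable $\eta$. For $y\ge1$ we have $C^{-1}\le u\le C$. Together with $u(x,Y)\le2u(x,y)$ for $y/2\le Y\le y$, this proves \eqref{eq:growth}.

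\subsection{Proof of Lemma \ref{lem:err}(i) and of the kernel bound}
Let $\chi$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. With $Y=Y_j$, put
\[
\theta_j(t)=\begin{cases}\chi(t/Y)\chi(2t)e^{-t},&j=0,\\\chi(t/Y)\big(\chi(2t)-\chi(t)\big)e^{(1-2^{1-j})t},&j\ge1.\end{cases}
\]
Only finitely many $\theta_j$ are non-zero for a given $y$, and by telescoping $\sum_j\theta_j(nY_j)e^{-nY_j}=e^{-ny}$ for integers $n\ge1$. In view of \eqref{eq:series}, statement (i) holds with
\[
k_{j,y}(s)=\frac1{2\pi Y}\int\big(c_q(t/Y)-z(y)\big)\theta_j(t)e^{-its/Y}\,dt.
\]

The function $\theta_j$ vanishes for $t\le\max(1/4,Y/2)$. It follows that $\theta_j$ and $(1+Y)\theta_j(t)/t$ stay in a bounded subset of the Schwartz space as $j$ and $y$ vary. On the support of $\theta_j$, \eqref{eq:N2} gives $|c_q(t/Y)-z(y)|\le C\eps(1+j+|\log t|)$. Therefore
\begin{equation}\label{eq:k1}
|k_{j,y}(s)|\le C\eps(1+j)/Y\le C\eps\,d_j(s)^2P_Y(s).
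\end{equation}
Next, write
\[
\big(c_q(t/Y)-z\big)\theta_j(t)=i\Psi_Y(t)\frac{\theta_j(t)}t+iqY\frac{\theta_j(t)}t-z\theta_j(t).
\]
The last two terms are bounded in the Schwartz space. The inverse Fourier transform of the first is $-iL_Yf$, where $(1+Y)f$ is bounded in the Schwartz space. By \eqref{eq:gammaY} and the bound on $\Pi_Y$, we have $|L_Yf(s)|\le C/(1+s^2)$. Hence
\begin{equation}\label{eq:k2}
|k_{j,y}(s)|\le CP_Y(s).
\end{equation}
The geometric mean of \eqref{eq:k1} and \eqref{eq:k2}, with weights $\eta$ and $1-\eta$, is the asserted bound. \qed

\subsection{Proof of Lemma \ref{lem:err}(ii)}
Choosing $i$ with $2^i\le1+|s|/Y<2^{i+1}$, we see that
\[
(1+|s|/Y)^{6\eta}P_Y(s)\le C\sum_{i\ge0}2^{(6\eta-1)i}P_{2^iY}(s).
\]
By the semigroup property and \eqref{eq:growth},
\begin{align*}
\int d_j(x-x')^{6\eta}P_{Y_j}(x-x')u(x',Y_j)\,dx'&\le C2^{6\eta j}\sum_{i\ge0}2^{(6\eta-1)i}u\big(x,(1+2^i)Y_j\big)\\
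&\le C2^{(1-2\eta)j}u(x,y).
\end{align*}
The Cauchy--Schwarz inequality with weights $2^{\mp(1-\eta)j}$ now gives
\begin{equation}\label{eq:CS}
u(x,y)\,Tf(x,y)^2\le C\sum_{j\ge0}2^{(1-\eta)j}\big(P_{Y_j}*(uf^2)(\cdot,Y_j)\big)(x).
\end{equation}

Fix $w_0=x_0+it$ and write $G_y(x)=G(w_0,x+iy)$, so that
\[
G_y(x)=\frac12\int_{|y-t|}^{y+t}P_s(x-x_0)\,ds.
\]
We claim that $P_Y*G_y\le24\,G_Y$ for $Y\ge y/2$. Convolution with $P_Y$ shifts the range of $s$ by $Y$, and the shifted range lies in $[(Y+t)/3,3(Y+t)]$. Since $P_s/P_{s'}\le\max(s/s',s'/s)$, we get
\[
(P_Y*G_y)(x)\le6(Y\wedge t)P_{Y+t}(x-x_0).
\]
Keeping only $s\ge Y\vee t$ in the integral for $G_Y$ gives $G_Y(x)\ge\frac14(Y\wedge t)P_{Y+t}(x-x_0)$. This proves the claim.

Multiply \eqref{eq:CS} by $G_y(x)$ and integrate over the half-plane. Use the claim, and substitute $Y=2^{j-1}y$ in the $j$-th term. We obtain
\[
\G\big[(Tf)^2\big](w_0)\le C\sum_{j\ge0}2^{(1-\eta)j}\,2^{1-j}\,\G\big[f^2\big](w_0)\le C\,\G\big[f^2\big](w_0).
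\]
Taking the supremum over $w_0$ completes the proof. \qed

\end{document}
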